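\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\numberwithin{equation}{section}

\newtheorem{Th}{Theorem}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Rem}[Th]{Remark}

\newcommand{\pff}{\noindent {\sc Proof.}\ }
\def\QED{\hfill$\square$ \vskip 10pt}
\def\R{\mathbb R}
\def\Ex{\mathbb E}
\def\P{\mathbb P}
\def\GW{\mathcal T}
\def\KT{\widehat{\mathcal T}}
\def\Sel{\mathcal S}
\def\Leb{\mathop{\rm Leb}\nolimits}
\def\law{\stackrel{\mathcal L}{=}}
\def\eps{\varepsilon}

\begin{document}

\begin{center}
{\LARGE\bf The limit spectral distribution of\\[3pt] uniform random trees has an\\[5pt] absolutely continuous part}\footnote{{\it Mathematics Subject Classification.} Primary: 60B20. Secondary: 60J80, 05C50, 47B80.

{\it Key words and phrases.} Random tree. Spectral measure. Critical branching process. Distributional equation. Characteristic function. Absolute continuity.}
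\end{center}

\begin{center}
{\it Claude. Autonomous unpublished manuscript}
\end{center}

\noindent{\bf Abstract.}
The eigenvalue distribution of a uniform random tree on $n$ vertices converges to a deterministic measure whose atoms are dense in the real line. It has been an open question whether this measure has any continuous part. We prove that it has an absolutely continuous part, with a density which is positive almost everywhere. More generally, for conditioned critical Galton--Watson trees of finite variance, the density is positive almost everywhere on the support. The Green function of the limit tree solves a distributional equation $X\law -1/(E+V+X)$ in which $V$ is purely atomic. The branching property is used to find, at every scale, many independent local modifications of the tree which move $X$ by an amount of that scale. A Fourier argument then gives a density.

\tableofcontents

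\section{Introduction}\label{intro}

Let $\xi$ be a random variable with values in $\{0,1,2,\dots\}$, let $p_k=\P(\xi=k)$, and assume that
\begin{equation}\label{hyp}
\Ex\xi=1,\qquad 0<\sigma^2:={\rm Var}\,\xi<\infty .
\end{equation}
Let $\GW_n$ be the Galton--Watson tree with offspring $\xi$, conditioned to have $n$ vertices, for the values of $n$ where this makes sense. A Poisson variable gives the uniform labelled tree, a geometric one the uniform plane tree, and a binomial one the uniform $m$-ary tree.

Seen from a uniformly chosen vertex, $\GW_n$ converges to an infinite tree with one end (Grimmett \cite{Gri}, Aldous \cite{Ald}). As a consequence, the empirical distribution of the eigenvalues of its adjacency matrix converges in probability to a deterministic measure $\mu$, the expected spectral measure of the limit tree at its root (Bhamidi, Evans and Sen \cite{BES}). If
$$
\Delta=\sup\{k:\ p_k>0\}\in[2,+\infty],
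$$
then all degrees are at most $\Delta+1$, so that $\mu$ is carried by $\{E\in\R: |E|\le 2\sqrt\Delta\}$.

Much is known about the atoms of $\mu$. For uniform labelled trees, Bauer and Golinelli \cite{BG} computed the mass at $0$, the atoms are dense in $\R$ \cite{BES}, and by a theorem of Salez \cite{Sal1} they include all totally real algebraic integers; see also \cite{Sal2}. Numerical work of Golinelli \cite{Gol} indicates that they carry only about a fifth of the mass.

The existing results on continuous parts require several ends. Bordenave, Sen and Vir\'ag \cite{BSV} proved that the expected spectral measure of a unimodular random tree with at least two ends is not purely atomic. Their proof uses bi-infinite paths, and they asked whether there is a continuous part for a critical Galton--Watson tree conditioned to survive, which is the limit tree above. Absolutely continuous spectrum has been found in some supercritical Galton--Watson trees by Arras and Bordenave \cite{AB}; see also the recent preprint \cite{Thr}. That route is closed here, because the spectral measure of the limit tree is almost surely singular (Remark~\ref{singular}). To our knowledge, the question of \cite{BSV} had remained open for every law satisfying (\ref{hyp}). We answer it in a stronger form.

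\begin{Th}\label{th1}
Under (\ref{hyp}), the measure $\mu$ has a nonzero absolutely continuous part. Its density is positive at Lebesgue-almost every point of $]-2\sqrt\Delta,2\sqrt\Delta[$. For uniform labelled trees and uniform plane trees, it is thus positive almost everywhere on $\R$.
\end{Th}

Theorem~\ref{th1} is derived from the study of the equation
\begin{equation}\label{fixed}
X\law-\frac1{E+V+X},
\end{equation}
where $E\in\R$ is fixed and $V$ is a sum of Green functions of finite trees, independent of $X$. This equation is satisfied by the Green function at the root of Kesten's size-biased tree.

\begin{Th}\label{th2}
For almost every $E\in\R$, the Green function at the root of Kesten's tree is almost surely real and its law has a density. If moreover $|E|<2\sqrt\Delta$, its support is the whole real line.
\end{Th}

Our starting point is the method of Chauvin, Liu and Pouyanne \cite{CLP} for the limit law of $m$-ary search trees, which builds on Liu \cite{Liu}. There, the branching property expresses the unknown through a sum of independent copies of itself. Its characteristic function is thereby raised to a power, and a bound strictly smaller than $1$ is improved, by a Gronwall-type argument, to a decay which gives a density. The support is obtained from the density of an irrational spiral.

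In (\ref{fixed}) the unknown occurs only once and $V$ takes countably many values, so the independent summands have to be found elsewhere. We obtain them by exchanging two fixed small trees in the fringe. An exchange at depth $n$ moves $X$ by roughly $e^{-2Ln}$, where $L$ is a Lyapunov exponent, and a critical tree conditioned to survive has roughly $n$ vertices at depth $n$. We show that, for each large $j$, there are $j^{1/4}$ exchanges whose effects are almost additive and comparable to $e^{-j}$. They raise a characteristic function to the power $j^{1/4}$ at frequencies of order $e^j$, and a Gronwall-type recursion over $j$ gives a continuous conditional density.

Two other ideas are borrowed. Keeping a sparse set of variables free while conditioning on the others is the device of free sites of Bourgain and Kenig \cite{BK}. Proving absolute continuity of a stationary measure by extracting independent summands at each scale is the strategy of Kittle \cite{Kit}. No result of these two papers is used.

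\medskip
Section~\ref{model} introduces the trees and their Green functions. Section~\ref{branches} estimates the effect of a modification of the tree, and Section~\ref{scales} constructs the exchanges. Theorem~\ref{th2} is proved in Section~\ref{secDensity} as part of Theorem~\ref{density}, from which Theorem~\ref{th1} is deduced in Section~\ref{secSpectral}.

\section{Definition of the limit tree}\label{model}

This section fixes the notation and the set of energies at which we work.

\subsection{Size-biased trees}

Trees are rooted, ordered and locally finite. The root is $o$ and the depth of a vertex $x$ is $|x|$. We write $x\preceq y$ when $x$ lies on the path from $o$ to $y$, and $x\prec y$ when in addition $x\ne y$. The subtree of $T$ formed by $x$ and its descendants is $T_x$, and $Z_n$ is the number of vertices of depth $n$.

Let $\GW$ be the unconditioned Galton--Watson tree, which is almost surely finite. \emph{Kesten's tree} $\KT$ has an infinite spine $o=s_0,s_1,\dots$. Independently for each $i$, the vertex $s_i$ has $k$ children with probability $kp_k$. One of them, chosen uniformly, is $s_{i+1}$, and the others are the roots of independent copies of $\GW$. The mean number of these copies is $\sigma^2$. Let $\KT^{(k)}$ be the finite tree obtained from $\KT$ by replacing the subtree at $s_k$ with an independent copy of $\GW$.

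We use three classical facts (see \cite{LPP}). The first is Kolmogorov's estimate
\begin{equation}\label{kolmo}
q_n:=\P(Z_n(\GW)>0)\sim\frac2{\sigma^2n}.
\end{equation}
The second is that the law of the first $n$ generations of $\KT$ has density $Z_n$ with respect to the corresponding law for $\GW$. The third is that, for $F\ge0$,
\begin{equation}\label{manytoone}
\Ex\sum_{y\in\GW,\ |y|=k}F(\GW,y)=\Ex F(\KT^{(k)},s_k).
\end{equation}

The local limit $\GW^*$ of $\GW_n$ is obtained by joining the root $o$ of $\GW$, by one edge, to the root of an independent copy of $\KT$ \cite{Ald}. The measure $\mu$ is the expected spectral measure of the adjacency operator of $\GW^*$ at $o$.

\begin{Lem}\label{growth}
Almost surely, $n^{0.99}\le Z_n(\KT)\le n^3$ for all large $n$.
\end{Lem}

\pff
The upper bound follows from $\Ex Z_n(\KT)=1+\sigma^2n$ and the Borel--Cantelli lemma. By the second fact above, $1/Z_n(\KT)$ is a positive supermartingale with mean $q_n$. The maximal inequality gives
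$$
\P\Big(\inf_{m\ge n}Z_m(\KT)\le(2n)^{0.99}\Big)\le q_n(2n)^{0.99},
$$
which is summable along powers of $2$.
\QED

\subsection{Green functions}

All our trees are finite or consist of one infinite ray carrying finite trees. The adjacency operator $A_T$ is then a direct sum of finite matrices plus a bounded operator. It is therefore essentially self-adjoint on finitely supported functions, and we identify it with its closure. For $\Im z>0$, let
$$
\Gamma_x(z)=\langle\delta_x,(A_{T_x}-z)^{-1}\delta_x\rangle .
$$
The Schur complement formula gives
\begin{equation}\label{rec}
-\frac1{\Gamma_x(z)}=z+\sum_{y\text{ child of }x}\Gamma_y(z).
\end{equation}

Let $S$ be the Stieltjes transform of a probability measure on $\R$. Recall that $S(E+i0)$ exists and is finite for almost every $E$, that $\pi^{-1}\Im S(E+i0)$ is a density of the absolutely continuous part, and that $\Leb\{E:|S(E+i0)|>t\}\le C/t$ with a universal constant (see \cite{AW}). Hence the integral of $|S(E+i0)|^{1/2}$ over a bounded interval has a bound which depends on the interval only.

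When $E$ is fixed, we write $\Gamma_x$ or $\Gamma_x(T)$ for $\Gamma_x(E+i0)$.

\begin{Def}
A real number $E$ is \emph{good} when the following conditions hold.
\begin{enumerate}
\item[(a)] $E$ is transcendental.
\item[(b)] For some $c>0$ and all $n$, the distance from $E$ to the spectrum of any tree with $n$ vertices is at least $c\,8^{-n}$.
\item[(c)] The limit $\Gamma_o(\KT)$ exists almost surely, and
$$
\Ex|\Gamma_o(\KT)|^{1/2}+\sum_{k\ge0}(k+1)^{-2}\,\Ex|\Gamma_o(\KT^{(k)})|^{1/2}<\infty .
$$
\end{enumerate}
\end{Def}

Almost every $E$ is good. For (b), apply the Borel--Cantelli lemma, there being at most $4^n$ trees with $n$ vertices. For (c), use the integral bound above and Fubini's theorem.

\begin{center}
\fbox{\begin{minipage}{0.9\textwidth}\it
From here on, a good energy $E$ is fixed. The positive constants $c$ and $C$ may depend on $E$ and on the law of $\xi$, and may change from line to line.
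\end{minipage}}
\end{center}

By (a), $\Gamma_x$ is a nonzero real number whenever $T_x$ is finite. In $\KT$, almost surely all the $\Gamma_x$ are finite, so they are nonzero and satisfy (\ref{rec}) with $z=E$. Let $V_i$ be the sum of the $\Gamma_y$ over the children $y\neq s_{i+1}$ of $s_i$. The $V_i$ are real and i.i.d., and $X=\Gamma_o(\KT)$ solves (\ref{fixed}) with $V\law V_0$.

\section{Asymptotics along branches}\label{branches}

We now describe how a change in a subtree is transmitted to the root. For $x\preceq y$, set
$$
\Pi(x,y)=\Pi_T(x,y)=\prod_{x\preceq w\prec y}\Gamma_w .
$$

\subsection{Sites and their levels}

By (\ref{hyp}), $p_0>0$ and $p_b>0$ for some $b\ge2$. For $i=0,1$, let $\mathfrak t_i$ be the following tree of height $2$: the root has $b$ children, the first $i+1$ of them have $b$ children each, and all other vertices are leaves. By (\ref{rec}),
$$
d_0:=\Gamma_o(\mathfrak t_1)-\Gamma_o(\mathfrak t_0)\ne0 .
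$$
A vertex $v$ is a \emph{site} of \emph{type} $i$ when $T_v=\mathfrak t_i$. \emph{Switching} $v$ means changing its type, and the resulting tree is denoted by $T^v$. Since $\mathfrak t_0$ and $\mathfrak t_1$ have the same height, no site descends from another one and switching does not change the set of sites.

The \emph{skeleton} of $T$ is obtained by marking the sites and deleting their strict descendants. Its number of vertices is denoted by $\#T$. The probability of a finite Galton--Watson tree is a product over its vertices. Therefore, in $\GW$ and in $\KT$, \emph{the types are i.i.d.\ given the skeleton}, with a Bernoulli law of fixed parameter $\alpha\in\,]0,1[$.

For a site $v$ and $x\preceq v$, let $D(x,v)=\Gamma_x(T^v)-\Gamma_x(T)$. When $T_x$ is finite, iterating (\ref{rec}) gives
\begin{equation}\label{diff}
D(x,v)=\pm d_0\,\Pi_T(x,v)\,\Pi_{T^v}(x,v).
\end{equation}
When $T_x$ is infinite, we only use $D(x,v)$ in situations where Lemma~\ref{perturb} below shows that it exists. The \emph{level} of $v$ in $T$ is
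$$
\lambda_T(v)=-\log|D(o,v)| .
$$

\subsection{Regular trees}

Consider the i.i.d.\ matrices
$$
Q_i=\begin{pmatrix}0&-1\\1&E+V_i\end{pmatrix}\in SL_2(\R).
$$
They satisfy $\Ex\|Q_i\|^{1/2}<\infty$, because $\Ex|V_i|^{1/2}\le\sigma^2\Ex|\Gamma_o(\GW)|^{1/2}$. Since $d_0\ne0$, the variable $V_i$ is not constant. The group generated by the support of $Q_i$, acting on $\R\cup\{\infty\}$, thus contains a nontrivial translation. The only finite orbit of this translation is $\{\infty\}$, and $Q_i$ maps $\infty$ to $0$. So the group is unbounded and preserves no finite set of lines.

Under these hypotheses, the theorems of Furstenberg and Le Page (\cite{LeP}; \cite{BL}, Part A, Chapters II and V) provide $L>0$ and $\theta_0>0$ such that
\begin{equation}\label{lepage}
\Ex\|Q_0\cdots Q_{k-1}w\|^\theta\le C\exp(kL\theta+Ck\theta^2)
\end{equation}
for all $k\ge1$, all $|\theta|\le\theta_0$ and all unit vectors $w\in\R^2$.

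\begin{Def}
A tree is \emph{$n$-regular} when, for all $x\prec y$ with $|y|\le n$, and with $k=|y|-|x|$,
\begin{equation}\label{R1}
\big|\log|\Pi(x,y)|+Lk\big|\le\sqrt k\,\log^2n ,
\end{equation}
and, if $y$ is a site and $T_x$ is finite,
\begin{equation}\label{R2}
\big|\log|D(x,y)|+2Lk\big|\le\sqrt k\,\log^2n .
\end{equation}
\end{Def}

\begin{Lem}\label{regular}
Each of $\GW$ and $\KT$ is $n$-regular with probability $1-O(n^{-10})$. Almost surely, $\KT$ is $n$-regular for all large $n$ and all its $\Gamma_x$ are real.
\end{Lem}

\pff
We first show that, in $\KT$ and in $\KT^{(k)}$, for $k\ge1$ and $R\ge1$,
\begin{equation}\label{onepath}
\P\Big(\big|\log|\Pi(o,s_k)|+Lk\big|>R\sqrt k\Big)\le Ce^{-cR}.
\end{equation}
Let $w_i$ be the column vector $(\Gamma_{s_i},1)$. By (\ref{rec}), $Q_iw_{i+1}=-w_i/\Gamma_{s_i}$, so that
$$
\log|\Pi(o,s_k)|=\log\|w_0\|-\log\|w_k\|-\log\frac{\|Q_0\cdots Q_{k-1}w_k\|}{\|w_k\|}.
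$$
The vector $w_k$ is independent of $Q_0,\dots,Q_{k-1}$. By (\ref{lepage}) with $\theta=\pm\theta_0/\sqrt k$, the last logarithm is within $R\sqrt k/3$ of $Lk$, outside an event of probability $Ce^{-cR}$. (If $w_k$ is complex, apply this to its real and imaginary parts.) By (c), each of the nonnegative variables $\log\|w_0\|$ and $\log\|w_k\|$ exceeds $R\sqrt k/3$ with probability at most $Ck^2e^{-R\sqrt k/6}\le Ce^{-R/12}$. This proves (\ref{onepath}).

Call a pair $x\prec y$ with $|y|\le n$ \emph{bad} if it violates (\ref{R1}) with the right-hand side divided by $3$. By (\ref{manytoone}) and (\ref{onepath}), the expected number of bad pairs in $\GW$ is at most $Cn^2e^{-c\log^2n}$. Switching one site multiplies the probability of a tree by a factor bounded above and below. The same bound therefore holds for the number of pairs such that $y$ is a site and $(x,y)$ is bad in $\GW^y$. With (\ref{diff}), this settles the case of $\GW$.

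In $\KT$, apply these bounds to the copies of $\GW$ attached to $s_0,\dots,s_{n-1}$, whose mean number is $\sigma^2n$, and apply (\ref{onepath}) to pairs of spine vertices. If $x$ is on the spine and the path from $x$ to $y$ leaves it by an edge $(s_i,w)$, then $\Pi(x,y)=\Pi(x,s_{i+1})\Pi(w,y)$, and (\ref{R1}) follows from the two previous cases. The Borel--Cantelli lemma gives regularity for all large $n$.

Finally, (\ref{rec}) gives $\Im\Gamma_o=|\Pi(o,s_n)|^2\,\Im\Gamma_{s_n}$. The first factor tends to $0$ and the law of the second does not depend on $n$. So $\Gamma_o$ is almost surely real, and the same holds for every $\Gamma_{s_n}$.
\QED

\subsection{Small perturbations}

For a vertex $u$, let $M_u=\max_{x\preceq y\preceq u}|\Pi(x,y)|\ge1$. Maximizing over $k$ in (\ref{R1}) shows that, in an $n$-regular tree,
\begin{equation}\label{Mu}
M_u^2\le\exp\Big(\frac{\log^4n}{2L}\Big)\qquad(|u|\le n).
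\end{equation}

\begin{Lem}\label{perturb}
Let $T$ be a tree whose $\Gamma_x$ are all finite and real. Let $U$ be a finite set of pairwise incomparable vertices, different from $o$, with finite subtrees. Let $T'$ be obtained by replacing each $T_u$, $u\in U$, with a finite tree, and use primes for quantities computed in $T'$. Set $\eps_u=\Gamma'_u-\Gamma_u$ and suppose that
$$
\kappa:=\sum_{u\in U}|u|\,M_u^2\,|\eps_u|\le\frac18 .
$$
Then all the $\Gamma'_x$ are finite and real, the ratios $\Gamma'_x/\Gamma_x$ are positive at the strict ancestors of $U$, and
\begin{equation}\label{pert}
\sum_{x\text{ strict ancestor of }U}\Big|\log\frac{\Gamma'_x}{\Gamma_x}\Big|\le4\kappa,
\qquad
\Gamma'_o-\Gamma_o=\sum_{u\in U}\eps_u\,\Pi(o,u)\,\Pi'(o,u).
\end{equation}
\end{Lem}

\pff
For a strict ancestor $x$ of $U$, let $r_x=\sum_{u\in U,\,u\succ x}M_u^2|\eps_u|$, so that $\sum_xr_x=\kappa$. We prove by induction on decreasing depth that $\Gamma'_x$ exists and that
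$$
\Big|\log\frac{\Gamma'_x}{\Gamma_x}\Big|\le4r_x,\qquad
\Gamma'_x-\Gamma_x=\sum_{u\in U,\,u\succ x}\eps_u\Pi(x,u)\Pi'(x,u).
$$
Let $d_x$ be the sum of $\Gamma'_y-\Gamma_y$ over the children $y$ of $x$. By the induction hypothesis, $|\Pi'(y,u)|\le e^{4\kappa}M_u\le2M_u$ for such a child $y$ and for $u\in U$ with $u\succeq y$. Hence $|\Gamma_xd_x|\le2r_x\le1/4$. By (\ref{rec}), $\Gamma'_x$ exists and equals $\Gamma_x/(1-\Gamma_xd_x)$. This gives the first relation. It also gives $\Gamma'_x-\Gamma_x=\Gamma_x\Gamma'_xd_x$, hence the second.
\QED

Applying the lemma to a single vertex and using (\ref{Mu}), we see that the high levels of a subtree are all shifted by almost the same amount.

\begin{Cor}\label{shift}
Let $n$ be large and let $T$ be an $n$-regular tree whose $\Gamma_x$ are real. If $1\le|u|\le n$, if $T_u$ is finite and if $v$ is a site of $T_u$ with $\lambda_{T_u}(v)\ge\sqrt n$, then
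$$
\big|\lambda_T(v)-\lambda_{T_u}(v)-t_u\big|\le n^{-2},
$$
where $t_u=-2\log|\Pi(o,u)|$ satisfies $\big|t_u-2L|u|\big|\le2\sqrt n\log^2n$.
\end{Cor}

\section{Sites at every scale}\label{scales}

Regularity locates the level of a site of depth $n$ only up to $\sqrt n\log^2n$, whereas we need sites with a level in a prescribed interval of bounded length. We obtain them by an induction on the scale which rests on the branching property.

\subsection{Finite trees}

Let $h_0$ be a large constant, to be fixed in Lemma~\ref{rich}, and set
$$
g=h_0^2,\qquad g_h=\min\{h/2,\ g-1/h\},\qquad K=\lceil2h_0^{3/2}/L\rceil^3 .
$$

\begin{Def}
A site $v$ of a finite tree $T$ is \emph{thin} when $\#T_x\le K(1+|v|-|x|)^5$ for all $x\preceq v$. For $h\ge h_0$, a finite tree $T$ is \emph{$h$-rich} when every closed interval of length $g_h$ contained in $[h,2h]$ contains the level $\lambda_T(v)$ of a thin site $v$ such that $h/(4L)\le|v|\le2h/L$.
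\end{Def}

\begin{Lem}\label{rich}
There are $c_0>0$ and $h_0$ such that $\P(\GW\text{ is $h$-rich})\ge c_0/h$ for all $h\ge h_0$.
\end{Lem}

\pff
Put $n=\lceil2h/L\rceil$. Each requirement below that $h$ be large is independent of $h_0$, and $h_0$ is chosen to meet all of them.

Let $\eps>0$. Stopping at the first generation $m\ge n/10$ for which $Z_m<\eps n$, we get
$$
\P\big(Z_{2n}>0\text{ and }Z_m<\eps n\text{ for some }m\in[n/10,n]\big)\le q_{\lceil n/10\rceil}\,\eps n\,q_n .
$$
By (\ref{kolmo}), we can fix $\eps$ so that this is at most $q_{2n}/2$ for large $n$. Moreover, with $N=\lceil n^{3/2}\rceil$, the probability that $\GW$ has more than $n^3$ vertices is at most $q_N+N/n^3=O(n^{-3/2})$. Let $F$ be the event that $\GW$ is $n$-regular, has at most $n^3$ vertices, and satisfies $Z_m\ge\eps n$ for all $m\in[n/10,n]$. By Lemma~\ref{regular}, there is $c_0>0$, independent of $h_0$, such that
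\begin{equation}\label{fat}
\P(F)\ge2c_0/h\qquad\text{for large }h.
\end{equation}

$\bullet$ Suppose that $h_0\le h\le h_0^{3/2}$, so that $g_h=h/2$. Given the first $m$ generations, the vertices of depth $m$ are sites independently, with a fixed positive probability. So, after removing from $F$ an event of probability at most $ne^{-cn}\le c_0/h$, there is a site at each depth $m\in[n/10,n]$.

Let $J\subset[h,2h]$ have length $h/2$ and midpoint $y$, and take a site of depth $\lfloor y/(2L)\rfloor$. Its level belongs to $J$ by (\ref{R2}), and it is thin because $n^3\le K$. Hence the tree is $h$-rich.

\smallskip
$\bullet$ Suppose that $h>h_0^{3/2}$ and that the result holds for $h'=h^{2/3}$. Given the first $m$ generations, the subtrees rooted at depth $m$ are independent copies of $\GW$. So, after removing from $F$ an event of probability at most $n\exp(-c_0\eps n/h')\le c_0/h$, an $h'$-rich subtree is rooted at each depth $m\in[n/10,n]$.

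Let $J\subset[h,2h]$ have length $g_h$ and midpoint $y$. Take $u$ of depth $\lfloor(y-\frac32h')/(2L)\rfloor$ such that $\GW_u$ is $h'$-rich. Since $\sqrt n\log^2n=o(h')$, Corollary~\ref{shift} gives $y-t_u=\frac32h'+o(h')$. The interval of length $g_{h'}\le h'/2$ centred at $y-t_u$ is therefore contained in $[h',2h']$. It contains $\lambda_{\GW_u}(v)$ for some site $v$ which is thin in $\GW_u$ and satisfies
$$
h'/(4L)\le|v|-|u|\le2h'/L .
$$
As $g_h-g_{h'}\ge1/h\ge2n^{-2}$, Corollary~\ref{shift} shows that $\lambda_\GW(v)\in J$. We have $|v|=y/(2L)+O(h')$, which lies in $[h/(4L),2h/L]$. Finally, for $x\prec u$,
$$
\#\GW_x\le n^3\le\big(h'/(4L)\big)^5\le(|v|-|x|)^5,
$$
so $v$ is thin in $\GW$. Hence the tree is $h$-rich.

In both cases, (\ref{fat}) gives the lower bound $c_0/h$. The lemma follows by induction.
\QED

\subsection{Selection of sites in the infinite tree}

We next choose sites of $\KT$ which interact very little. The choice must not depend on the types.

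For a site $v$ with $|v|\ge2$, let $\ell(v)=\lceil\log^5|v|\rceil$. Call $v$ a \emph{candidate} when $\ell(v)\le|v|/2$ and its ancestor $u(v)$ of depth $|v|-\ell(v)$ satisfies
\begin{equation}\label{cand}
\#\KT_{u(v)}\le K(1+\ell(v))^5 .
\end{equation}
Two distinct candidates $v,w$ are \emph{in conflict} when $u(v)$ and $u(w)$ are comparable. Give the vertices i.i.d.\ labels, uniform on $[0,1]$ and independent of the tree. Let $\Sel$ be the set of candidates whose label is smaller than the labels of all candidates in conflict with them.

The set $\Sel$ is a function of the skeleton and of the labels. The vertices $u(v)$, $v\in\Sel$, are pairwise incomparable, and $v$ is the only element of $\Sel$ in $\KT_{u(v)}$. Set
$$
\Sel^r=\{v\in\Sel:|v|\ge r\},\qquad
\kappa_r=\sum_{v\in\Sel^r}|u(v)|\,M_{u(v)}^2\,|D(u(v),v)| .
$$

\begin{Prop}\label{select}
The following assertions hold almost surely.
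\begin{enumerate}
\item[(i)] $\kappa_r=O(r^{-10})$ as $r\to\infty$.
\item[(ii)] For every large integer $j$, there is a set $\Sel_j\subset\Sel$ of $\lceil j^{1/4}\rceil$ sites, all of depth at least $j/(3L)$ and with levels in $[j,j+g]$.
\end{enumerate}
\end{Prop}

\pff
(i) If $v\in\Sel$ has large depth $n$, then (\ref{R2}) gives $|D(u(v),v)|\le\exp(-L\log^5n)$. The assertion follows from (\ref{Mu}) and from $Z_n\le n^3$.

(ii) We begin with a deterministic remark. Let $v$ be a candidate. Among the candidates $w$ such that $u(w)\preceq u(v)$, including $v$, choose one for which $u(w)$ is closest to the root. The subtree $\KT_{u(w)}$ contains $v$ and every candidate in conflict with $v$. Since $|w|/2\le|u(w)|\le|v|$, we get from (\ref{cand})
\begin{equation}\label{conflict}
\#\KT_{u(w)}\le C\log^{25}|v| .
\end{equation}

Now put $h=j^{2/3}$, $m=\lfloor(j-\frac32h)/(2L)\rfloor$ and $n=\lceil j/L\rceil$. Given the first $m$ generations and $s_m$, the subtrees rooted at the other vertices of depth $m$ are independent copies of $\GW$. By Lemmas~\ref{growth} and~\ref{rich}, the Chernoff bound and the Borel--Cantelli lemma, at least $j^{0.3}$ of them are $h$-rich for all large $j$.

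Let $\KT_u$ be one of them. By Corollary~\ref{shift}, the interval of length $g_h$ centred at $j+g/2-t_u$ lies in $[h,2h]$. Choose, as a function of the tree, a site $v$ which is thin in $\KT_u$, whose level in $\KT_u$ is in this interval, and such that $h/(4L)\le|v|-|u|\le2h/L$. Since $g_h+2n^{-2}\le g$, its level in $\KT$ belongs to $[j,j+g]$. Its depth is equivalent to $j/(2L)$. It is a candidate, because $\ell(v)<h/(4L)$ and $v$ is thin in $\KT_u$.

By (\ref{conflict}), at most $C\log^{25}j$ candidates are in conflict with $v$, and they are within distance $C\log^{25}j$ of $v$, hence in $\KT_u$. Given the tree, the chosen sites therefore belong to $\Sel$ independently, each with probability at least $c\log^{-25}j$. A second use of the Chernoff bound and of the Borel--Cantelli lemma proves (ii).
\QED

\section{Density and support}\label{secDensity}

This section contains the Fourier argument. We need a lower bound on the density of $\Gamma_o(\KT)$ together with some control of the function
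$$
\psi_T(x)=(-1)^{|x|}\,\Pi(o,x)\,\Gamma_x,\qquad x\in T .
$$
By (\ref{rec}), this function satisfies $(A_T-E)\psi_T=\delta_o$ pointwise. We denote its $\ell^2$ norm by $\|\psi_T\|$.

\begin{Th}\label{density}
Let $E$ be good and let $X=\Gamma_o(\KT)$.
\begin{enumerate}
\item[(i)] The law of $X$ is absolutely continuous on $\R$.
\item[(ii)] There are a nonempty open interval $I$ and constants $c>0$, $B<\infty$ such that, for every interval $J\subset I$,
$$
\P\big(X\in J,\ \|\psi_{\KT}\|^2\le B\big)\ge c\Leb(J).
$$
\item[(iii)] If $|E|<2\sqrt\Delta$, the support of $X$ is $\R$.
\end{enumerate}
\end{Th}Two lemmas prepare the proof. The first turns independent summands at every scale into a continuous density.

\begin{Lem}\label{fourier}
Let $\nu$ be a probability measure on $\R$, let $0<c_1<c_2$ and let $N_j=\lceil j^{1/4}\rceil$. Suppose that, for each large $j$, there are random variables $W$, $Y$, $a_i$, $\omega_i$ $(1\le i\le N_j)$ such that $W$ has law $\nu$ and:
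\begin{itemize}
\item the $\omega_i$ are independent Bernoulli variables, each of parameter $\alpha$ or $1-\alpha$, and are independent of $(Y,a_1,\dots,a_{N_j})$;
\item almost surely, $c_1e^{-j}\le|a_i|\le c_2e^{-j}$ and $|W-Y-\sum_ia_i\omega_i|\le j^{-2}e^{-j}$.
\end{itemize}
Then $\nu$ has a bounded continuous density.
\end{Lem}

\pff
Let $t_0=1/(ec_2)$. Take a Schwartz function $\chi$ whose Fourier transform equals $1$ on $[-t_0/2,t_0/2]$ and vanishes outside $[-t_0,t_0]$. Write
$$
\chi_j(x)=e^j\chi(e^jx),\qquad f_j=\nu*\chi_j,\qquad m_j=\|f_j\|_\infty<\infty .
$$
Take also a Schwartz function $\theta\ge{\bf 1}_{[-1,1]}$ whose Fourier transform is supported in $[-t_0/2,t_0/2]$, and define $\theta_j$ in the same way. Then $\nu*\theta_j=f_j*\theta_j$, so that $\nu([x-e^{-j},x+e^{-j}])\le Ce^{-j}m_j$ for all $x$. Summing over intervals and using $|W-Y|\le CN_je^{-j}$, we obtain
\begin{equation}\label{conc}
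\Ex\frac{e^j}{1+e^{2j}(x-W)^2}\le Cm_j,\qquad
\Ex\frac{e^j}{1+e^{2j}(x-Y)^2}\le CN_j^2m_j .
\end{equation}

Let $\phi=\chi_1-\chi$. Its Fourier transform is supported in $\{t_0/2\le|t|\le1/c_2\}$, and
$$
f_{j+1}(x)-f_j(x)=e^j\,\Ex\phi\big(e^j(x-W)\big).
$$
By the first bound in (\ref{conc}) and the decay of $\phi'$, replacing $W$ with $Y+\sum a_i\omega_i$ changes the right-hand side by at most $Cj^{-2}m_j$.

Condition on $Y$ and the $a_i$, and let $\Phi(w)$ be the conditional mean of $\phi(w-e^j\sum a_i\omega_i)$. The Fourier transform of $\Phi$ is that of $\phi$ multiplied by the $N_j$ characteristic functions of the variables $-e^ja_i\omega_i$. On its support, $c_1t_0/2\le|te^ja_i|\le1$, so each of these factors has modulus at most $e^{-c}$, and its first two derivatives are bounded. The Fourier transform of $\Phi$ and its second derivative are thus bounded by $CN_j^2e^{-cN_j}$, whence
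$$
|\Phi(w)|\le\frac{CN_j^2e^{-cN_j}}{1+w^2}.
$$
With the second bound in (\ref{conc}), this yields
$$
\|f_{j+1}-f_j\|_\infty\le\eta_jm_j,\qquad\eta_j=C\big(j^{-2}+N_j^4e^{-cN_j}\big).
$$
Since $\sum\eta_j<\infty$ and $m_{j+1}\le(1+\eta_j)m_j$, the sequence $(m_j)$ is bounded, and $(f_j)$ converges uniformly. Its limit in the sense of distributions is $\nu$.
\QED

The second lemma plays the part of the spiral in \cite{CLP}.

\begin{Lem}\label{rotation}
If $k\ge2$ and $|E|<2\sqrt k$, the values $\gamma_n$ of $\Gamma_o$ on the complete $k$-ary trees of height $n\ge0$ are dense in $\R$.
\end{Lem}

\pff
Write $E=2\sqrt k\cos\vartheta$ with $0<\vartheta<\pi$. As $E$ is transcendental, $\vartheta/\pi$ is irrational. From $\gamma_0=-1/E$ and $\gamma_{n+1}=-1/(E+k\gamma_n)$, we get by induction
$$
-\frac1{\gamma_n}=\sqrt k\,\frac{\sin((n+2)\vartheta)}{\sin((n+1)\vartheta)}
=\sqrt k\,\big(\cos\vartheta+\sin\vartheta\cot((n+1)\vartheta)\big).
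$$
These numbers are dense in $\R$, and so are the $\gamma_n$.
\QED

\noindent{\sc Proof of Theorem~\ref{density}.}
Fix a deterministic integer $r$ such that $\Omega_r=\{\kappa_r\le1/8\}$ has positive probability. By Proposition~\ref{select}, $\P(\Omega_r)\to1$ as $r\to\infty$.

\smallskip
$\bullet$ {\it Resampling.}
Let $T$ be a copy of $\KT$ with its labels. Let $T'$ be obtained by drawing afresh the types of all the sites of $\Sel^r$. Let $T^N$ be obtained by using these new types only at the sites of $\Sel^r$ of depth at most $N$. Given the skeleton and the labels, the types are i.i.d. Hence $T'$ and $T^N$ both have the law of $\KT$.

Moreover, $T^N$ and $T'$ agree up to depth $N$. A measurable function of $\KT$ is a limit in probability of functions of finitely many generations. It follows that
$$
\Gamma_o(T^N)\to\Gamma_o(T'),\qquad\|\psi_{T^N}\|\to\|\psi_{T'}\|
$$
in probability, hence almost surely along a deterministic subsequence. These norms are almost surely finite by (\ref{R1}) and Lemma~\ref{growth}.

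We now condition on $T$ and its labels, and fix a realization in $\Omega_r$ for which all the preceding almost sure statements hold. In the next two steps, constants may depend on this realization. Let $\nu$ be the conditional law of $\Gamma_o(T')$. Lemma~\ref{perturb} applies to any finite set of switches in $\Sel^r$, with $U$ the set of the corresponding $u(v)$ and with
$$
\eps_{u(v)}=\eps(v):=D(u(v),v),
$$
computed in $T$.

\smallskip
$\bullet$ {\it Bound on the norm.}
Outside the modified subtrees $T_{u(v)}$, (\ref{pert}) gives $|\psi_{T^N}|\le e^{1/2}|\psi_T|$. On a modified subtree, $\psi_{T^N}$ is $\pm\Pi_{T^N}(o,u(v))$ times the function $\psi$ of a finite tree with at most $C\log^{25}|v|$ vertices, by (\ref{cand}). By condition (b), the squared norm of the latter function is at most $C\exp(C\log^{25}|v|)$. Therefore, for all $N$,
$$
\|\psi_{T^N}\|^2\le e\|\psi_T\|^2+C\sum_{v\in\Sel^r}|\Pi_T(o,u(v))|^2\exp(C\log^{25}|v|)=:B_T .
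$$
The sum is finite by (\ref{R1}) and Lemma~\ref{growth}. Hence $\|\psi_{T'}\|^2\le B_T$ almost surely.

\smallskip
$\bullet$ {\it Continuous conditional density.}
Let $j$ be large, so that $\Sel_j\subset\Sel^r$, and let $N$ exceed the depths of the sites of $\Sel_j$. For $v\in\Sel_j$, let $\omega_v$ be the indicator that $v$ has different types in $T$ and $T'$. Let $\widetilde T$ be the tree $T^N$ in which the sites of $\Sel_j$ are given back their types in $T$. Set
$$
Y=\Gamma_o(\widetilde T),\qquad a_v=\eps(v)\,\Pi_{\widetilde T}(o,u(v))^2 .
$$
The $\omega_v$ are independent Bernoulli variables of parameter $\alpha$ or $1-\alpha$, and they are independent of $\widetilde T$.

Apply Lemma~\ref{perturb} from $T$ to $\widetilde T$, and from $T$ to $T^v$. It shows that both $|a_v|$ and $|D(o,v)|$ are within a factor $e$ of $|\eps(v)|\,\Pi_T(o,u(v))^2$. Since $\lambda_T(v)\in[j,j+g]$,
$$
e^{-g-2}e^{-j}\le|a_v|\le e^2e^{-j}.
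$$
The first of these applications also shows that $M_{u(v)}^2$ is multiplied by at most $e$ in passing from $T$ to $\widetilde T$. We can therefore apply Lemma~\ref{perturb} from $\widetilde T$ to $T^N$, with $\kappa\le e\kappa_{j/(3L)}=O(j^{-10})$. This gives, for large $j$ and uniformly in $N$,
$$
\Big|\Gamma_o(T^N)-Y-\sum_{v\in\Sel_j}a_v\omega_v\Big|\le Cj^{-10}\sum_{v\in\Sel_j}|a_v|\le j^{-2}e^{-j}.
$$
For fixed $j$, the joint laws of $(\Gamma_o(T^N),Y,(a_v),(\omega_v))$ are tight along our subsequence. Any limit point satisfies the hypotheses of Lemma~\ref{fourier} at scale $j$. So $\nu$ has a continuous density.

\smallskip
$\bullet$ {\it Conclusion.}
The law of $X$ is the mean of the conditional laws $\nu$. Its singular part thus has mass at most $1-\P(\Omega_r)$, and letting $r\to\infty$ proves (i).

A continuous probability density is bounded below by a positive constant on some interval with rational endpoints. By countability, there are deterministic $I$, $c'>0$ and $B$ such that, with positive probability, $B_T\le B$ and $\nu\ge c'\Leb$ on $I$. Taking the mean gives (ii).

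For (iii), take $k\ge2$ with $p_k>0$ and $|E|<2\sqrt k$. For every $n$, the variable $V$ takes the value $\gamma_n-(k-2)/E$ with positive probability. By Lemma~\ref{rotation}, its support is $\R$. By (\ref{fixed}), so is the support of $X$.
\QED

Since almost every $E$ is good, Theorem~\ref{th2} is proved.

\section{The absolutely continuous part of the spectrum}\label{secSpectral}

It remains to pass from the law of $X$ at a fixed energy to the measure $\mu$. The bound on $\psi$ allows us to leave the real axis.

\begin{Lem}\label{offaxis}
If the $\Gamma_x$ are finite and real and if $\|\psi_T\|<\infty$, then, for every $\eta>0$,
$$
|\Gamma_o(E+i\eta)-\Gamma_o|\le\eta\|\psi_T\|^2 .
$$
\end{Lem}

\pff
The function $\psi=\psi_T$ is in $\ell^2$ and satisfies $(A_T-E)\psi=\delta_o$ pointwise. By essential self-adjointness, it belongs to the domain of $A_T$. Let $m$ be its spectral measure, which has mass $\|\psi\|^2$. The spectral measure of $\delta_o$ is $(t-E)^2m(dt)$, and $\Gamma_o=\psi(o)=\int(t-E)\,m(dt)$. Hence
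$$
\Gamma_o(E+i\eta)-\Gamma_o=i\eta\int\frac{t-E}{t-E-i\eta}\,m(dt),
$$
and the integrand has modulus at most $1$.
\QED

\noindent{\sc Proof of Theorem~\ref{th1}.}
Let $G(z)=\langle\delta_o,(A_{\GW^*}-z)^{-1}\delta_o\rangle$, so that $\Ex G$ is the Stieltjes transform of $\mu$. Let $\Gamma(z)$ and $\widehat\Gamma(z)$ be the Green functions at the roots of the two independent trees $\GW$ and $\KT$ which form $\GW^*$. By (\ref{rec}),
\begin{equation}\label{glue}
-\frac1{G(z)}=\widehat\Gamma(z)-\frac1{\Gamma(z)},\qquad\Im\Big(-\frac1{G(z)}\Big)\ge\Im z .
\end{equation}

Let $E$ be good with $|E|<2\sqrt\Delta$, and let $I$ and $B$ be given by Theorem~\ref{density}. Choose $k\ge2$ with $p_k>0$ and $|E|<2\sqrt k$. By Lemma~\ref{rotation}, there is a complete $k$-ary tree $\mathfrak t$ such that $x_0:=1/\Gamma_o(\mathfrak t)$ belongs to $I$. Note that $\P(\GW=\mathfrak t)>0$. For small $\eta>0$, the event
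$$
F_\eta=\big\{\GW=\mathfrak t,\ \ |\Gamma_o(\KT)-x_0|\le\eta,\ \ \|\psi_{\KT}\|^2\le B\big\}
$$
has probability at least $c\eta$.

On $F_\eta$, the function $1/\Gamma(z)$ is a fixed rational function, analytic at $E$ with value $x_0$. By Lemma~\ref{offaxis} and (\ref{glue}), the number $-1/G(E+i\eta)$ then has modulus at most $C\eta$ and imaginary part at least $\eta$. So $\Im G(E+i\eta)\ge1/(C^2\eta)$ on $F_\eta$. Since $\Im G\ge0$ always,
$$
\liminf_{\eta\downarrow0}\ \Im\,\Ex G(E+i\eta)>0 .
$$
For almost every $E$, the left-hand side is $\pi$ times the density of the absolutely continuous part of $\mu$ at $E$. This proves the theorem.
\QED

\begin{Rem}\label{singular}
By Lemma~\ref{regular}, formula (\ref{glue}) and Fubini's theorem, almost surely $G(E+i0)$ is real for almost every $E$. The spectral measure of $\GW^*$ at its root is therefore almost surely singular. The absolutely continuous part of $\mu$ is created by averaging alone, although the model has no continuous random parameter.
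\end{Rem}

\begin{Rem}
The proof works at Lebesgue-almost every energy, so it does not decide whether $\mu$ also has a singular continuous part. It does not cover offspring laws of infinite variance, nor recursive trees and search trees, for which the subtrees attached to the spine are not identically distributed.
\end{Rem}

\end{document}
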